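\documentclass[10pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\T{{\mathbf T}}
\def\kk{{\mathbf k}}
\def\mm{{\mathfrak m}}
\def\eps{\varepsilon}
\def\NN{{\mathcal N}}
\def\EE{{\mathcal E}}
\def\DD{{\mathcal D}}
\def\RR{{\mathcal R}}
\def\Nm{\operatorname{Nm}}
\def\Fib{\operatorname{Fib}}
\def\Div{\operatorname{div}}
\def\divider#1{\medskip\noindent$\bullet\quad${\bf #1}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title[Failure of long-time decay]{Failure of long-time decay for the defocusing cubic Schr\"odinger equation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth compact perturbation $M$ of $\R^3$, the energy of a linear Schr\"odinger wave eventually leaves every compact set. When $M$ is non-trapping the same is true for small solutions of the cubic equation. We show that this nonlinear statement fails in the presence of trapping, even with the defocusing sign. We construct a compact perturbation $M$, and smooth solutions with data as small as desired in any given Sobolev space, which keep a positive amount of energy in a fixed ball for all time and therefore do not scatter in the energy space. This energy moves to infinite frequency, and the $H^s$ norm grows like $(t^{1/2}/\log^3 t)^{s-1}$ for every $s>1$. The cascade runs along a chain of trapped modes with Fibonacci wave vectors and is steered by weak waves arriving from infinity, which we produce with a nonlinear form of Enss' decomposition.
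\end{abstract}

\maketitle

\section{Introduction}

Let $M=(\R^3,g)$, where $g$ is a smooth metric that is Euclidean outside a ball $B(0,R_0)$. As in \cite{rt} we call $M$ a \emph{compact perturbation} of $\R^3$. We put $H:=-\Delta_M$ and $H_0:=-\Delta_{\R^3}$, and study the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
iu_t=Hu+|u|^2u .
\end{equation}
We use the norms $\|u\|_{H^s}:=\|(1+H)^{s/2}u\|_{L^2(M)}$, which are equivalent to the Euclidean ones, and write $H^\infty:=\bigcap_sH^s$. The equation is energy-subcritical, and its conserved mass and energy control the $H^1$ norm.

The operator $H$ has purely absolutely continuous spectrum. By the RAGE theorem every solution of the \emph{linear} equation with data in $H^1$ therefore satisfies
\begin{equation}\label{rage}
\lim_{t\to+\infty}\int_{|x|\le R_0}|\nabla u(t)|_g^2\,dg=0 .
\end{equation}
No hypothesis on the geodesics is needed here. Trapping can delay a linear wave, but cannot hold it forever. Our question is whether \eqref{rage} survives for \eqref{nls}, at least when the data are small and smooth.

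We first describe what is known. In Euclidean space every $H^1$ solution scatters, meaning that it approaches a linear solution in $H^1$ \cite{gv}, and \eqref{rage} follows. For non-trapping $M$, Rodnianski and Tao \cite{rt} proved a global-in-time local smoothing estimate by a quantitative form of Enss' method \cite{enss}. Together with \cite{st} this gives global Strichartz estimates, and hence scattering for small data. They also expressed the hope that their method would apply to nonlinear problems. The global linear theory has since been extended to much more general ends \cite{mmt,rt2,hz} and to thin hyperbolic trapped sets \cite{bgh,bm}, and small data scattering for the mass-critical equation with such trapping is proved in \cite{bm}.

Much less is known about stable trapping. Lafontaine and Shakarov \cite{ls} proved scattering in $H^s$, $s<1$, for a cubic equation with arbitrary trapping, after adding a damping term that covers the perturbation. For wave equations, stable trapping has been observed numerically to cause turbulence \cite{bcps}, and Kehle and Moschidis \cite{km} proved norm inflation over finite times on Schwarzschild--AdS spacetimes. There is a related question of Bourgain \cite{bourgain}, whether Sobolev norms can be unbounded for \eqref{nls} on a torus. Large finite growth was obtained in \cite{ckstt} and unbounded orbits on $\R\times\T^d$ in \cite{hptv}; for infinite cascades on the square torus see the recent preprint \cite{chen}. In these last settings the confinement is exact in the periodic directions, whereas on $M$ every linear wave escapes to a three-dimensional Euclidean end.

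Our main result is that \eqref{rage} and small data scattering both fail for \eqref{nls}.

\begin{theorem}\label{main}
There is a compact perturbation $M$ of $\R^3$ with the following property. For every $k\ge1$ and $\eps_0>0$ there is a solution $u\in C([0,\infty);H^\infty)$ of \eqref{nls} with $\|u(0)\|_{H^k}\le\eps_0$ such that:
\begin{itemize}
\item[(i)] for some $E>0$,
$$\lim_{t\to+\infty}\int_{|x|\le R_0}|\nabla u(t)|_g^2\,dg=E;$$
\item[(ii)] for every $s>1$ there is $C=C(u,s)$ such that, for all large $t$,
$$C^{-1}\Big(\frac{t^{1/2}}{\log^3t}\Big)^{s-1}\le\|u(t)\|_{H^s}\le C\Big(\frac{t^{1/2}}{\log^3t}\Big)^{s-1};$$
\item[(iii)] there is $u_+\in H^\infty$ with $\|u(t)-e^{-itH_0}u_+\|_{H^s}\to0$ for every $s<1$.
\end{itemize}
In place of smallness in $H^k$, one may prescribe $E\in(0,1]$ and require $\|u(0)\|_{H^1}^2\le E+\eps_0$.
\end{theorem}

By (i) and \eqref{rage}, $u$ does not approach a solution of either the free or the perturbed linear equation in $H^1$. By (iii) the obstruction is not a bound state, since all of the mass is radiated. The last sentence of the theorem says that nearly all of the energy can nevertheless stay behind. The proof works equally well for the focusing sign.

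The theorem has limits. The metric is a specially chosen one, explicit near a flat torus and arbitrary (up to two reflection symmetries) outside a solid torus. The solutions are also special, and we do not claim that their data are Schwartz. We say nothing about large data on non-trapping manifolds.

Here is an informal account of the proof. A wave of unit energy and frequency $N$ has mass $N^{-2}$, so a cascade to infinite frequency must discard its mass while keeping its energy. We use an interaction in which two trapped waves with almost perpendicular wave vectors merge into a third, and give up the surplus mass to a wave of bounded frequency, which is not trapped. The interaction is stimulated by a weak wave of that bounded frequency sent in from infinity, which we call the \emph{catalyst}. Its envelope is at our disposal. In the $j$th stage we choose it so that the lowest of the three trapped modes is emptied exactly.

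The catalysts must have finite total mass, so the $j$th one is weaker than the trapped waves by a factor $j^{-6}$. The stages are then long, and the only available bound for the growth of an error during a stage is $\exp(Cj^6)$. Since $j\sim\log t$, we need an approximate solution that is more accurate than any power of $t$. Two things make this possible. The first is arithmetic: the wave vectors are built from Fibonacci numbers, and we show that none of their harmonics up to order $j^8$ is resonant, apart from the intended ones. The second is that the region $|x|\le t^{2/3}$ is convex in spacetime. We make an explicit expansion only in this region. Outside it we propagate outgoing sources forward in time and incoming sources backward, so that neither disturbs the interior. Enss' decomposition thus serves here to build a solution that does not decay.

Several ingredients have antecedents. Cascades through resonant rectangles appear in \cite{ckstt}, and with a vertex at the zero mode in \cite{cf}. Chabert \cite{chabert} switches on one resonance at a time by means of an external potential. A model chain of triads with Fibonacci frequencies is studied in \cite{vsf}. Our expansion resembles the refined profiles of \cite{cm}. The decomposition into wave packets follows Davies \cite{davies}, and the passage from an approximate to an exact solution by solving backward from infinity is a standard device, as in \cite{merle}.

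\section{Notation}

Let $\phi:=(1+\sqrt5)/2$ and $\NN(u):=|u|^2u$. The construction has two parameters, a large integer $J$ and an amplitude $\delta$ with $\exp(-J^{3/2})\le\delta\le1$. For $j\ge J$ put
$$N_j:=\phi^{j/2},\qquad \eps_j:=\delta/N_j,\qquad \eta_j:=j^{-6},\qquad T_j:=\eta_j^{-1}\eps_j^{-2},$$
$$t_J:=T_J,\qquad t_{j+1}:=t_j+T_j,\qquad R_j:=2t_{j+1}^{2/3}.$$
The interval $[t_j,t_{j+1})$ is the $j$th \emph{stage}. Note that $t_j\sim T_j$ and $j\lesssim\log T_j\lesssim j^{3/2}$.

Estimates involving $k$ derivatives are asserted for every $k$. Constants may depend on $M$ and $k$, but not on $j$, $J$ or $\delta$. The letter $L$ denotes a quantity of the form $Cj^C$, which may change from line to line, and $o(1)$ refers to $j\to\infty$ unless another limit is indicated. A quantity is \emph{negligible} if it is $O(\exp(-j^8))$. A bounded range of $j$ can be absorbed into the constants, so in estimating $k$ derivatives we may assume that $j$ is large depending on $k$. The objects we construct do not depend on $k$.

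A function is \emph{Gevrey} if its derivatives of order $n\ge1$ are bounded by $(Cn)^{Cn}$. This class contains bump functions and is preserved by products and by composition with analytic functions. We fix a radial bump function $\chi$ on $\R^3$, equal to $1$ on $B(0,1)$ and supported in $B(0,3/2)$. On $[t_J,\infty)\times\R^3$ we use the norms
$$\|v\|_{S^k}:=\|v\|_{L^\infty_tH^k_x}+\|v\|_{L^2_tW^{k,6}_x}.$$

\section{Overview of proof}

The approximate solution has an inner and an outer part. The first is built in Sections \ref{modes-sec}--\ref{amp-sec}, and the second in Sections \ref{ext-sec} and \ref{psd-sec}.

\begin{proposition}[Inner solution]\label{inner}
There are a compact perturbation $M$ and a constant $c_0>1$ such that, for $J$ large, there is a function $U=U_{hi}+U_{lo}$ on $[t_J,\infty)\times M$, smooth up to the endpoints on each stage, with the following properties on the $j$th stage. The function $U_{hi}$ is supported in $B(0,R_0)$, and
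\begin{gather}
\|U_{hi}(t)\|_{C^k}\lesssim\eps_jN_j^k,\qquad \int|\nabla U_{hi}(t)|_g^2\,dg=(c_0+o(1))\delta^2,\label{uhi}\\
\|U_{lo}(t)\|_{W^{k,6}}+R_j^{-1/2}\|U_{lo}(t)\|_{H^k}\lesssim\eta_j\eps_j.\label{ulo}
\end{gather}
We have $iU_t-HU-\NN(U)=F_0+\Div F_1+\EE$, where $F_0,F_1$ are supported in $R_j\le|x|\le2R_j$ and
\begin{equation}\label{fbound}
\|F_0\|_{L^1_tH^k_x}+R_j^{1/2}\|F_1\|_{L^2_tH^k_x}\lesssim j^{-3}.
\end{equation}
Both $\|\EE\|_{L^1_tH^k_x}$ and the $H^k$ norm of the jump of $U$ at $t_{j+1}$ are negligible.
\end{proposition}

\begin{proposition}[Outer solution]\label{outer}
For $J$ large there is $v\in C([t_J,\infty);H^\infty)$, supported in $|x|\ge t^{2/3}$, such that $\|v\|_{S^k}\lesssim J^{-1/2}$ and
$$iv_t-H_0v=-F_0-\Div F_1+\NN(U_{lo}+v)-\NN(U_{lo})+\EE',$$
where the $L^1_tH^k_x$ norm of $\EE'$ on the $j$th stage is negligible. Moreover $e^{itH_0}v(t)$ converges in every $H^k$ as $t\to+\infty$.
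\end{proposition}

Let us deduce Theorem \ref{main}. The supports of $v$ and $U_{hi}$ are disjoint, so $\tilde u:=U+v$ solves \eqref{nls} with error $\EE+\EE'$. On the $j$th stage we use the norm
$$\|w\|_{k,j}:=\|(1+H/N_j^2)^{k/2}w\|_{L^2(M)}\sim\sum_{i\le k}N_j^{-i}\|\nabla^iw\|_{L^2},\qquad k\ge2,$$
which is preserved by $e^{-itH}$. Put $B(t):=\sum_{i\le k}N_j^{-i}\|\nabla^i\tilde u(t)\|_{L^\infty}$. By the two propositions and Sobolev embedding, the integral of $B^2$ over the stage is $O(T_j\eps_j^2+1)=O(j^6)$. The Leibniz rule and the Moser estimate give
$$\|\NN(\tilde u+w)-\NN(\tilde u)\|_{k,j}\lesssim(B+\|w\|_{L^\infty})^2\|w\|_{k,j}.$$

For $n>J$, solve \eqref{nls} backward from the data $\tilde u(t_n)$ at time $t_n$, using the elementary local theory in the algebra $H^k$, and write the solution as $\tilde u+w$. As long as $\|w\|_{L^\infty}\le\eps_i$ on the $i$th stage for each $i\ge j$, Gronwall's inequality gives, on the $j$th stage,
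\begin{equation}\label{gronwall}
\|w(t)\|_{k,j}\lesssim\sum_{i\ge j}\exp(Ci^7-i^8)\lesssim\exp(-j^8/2).
\end{equation}
Here we have included the jumps of $\tilde u$ and the bounded factor lost when the norm is changed between stages. For $k=2$ and $J$ large, \eqref{gronwall} implies $\|w\|_{L^\infty}\le\eps_j/2$. By continuity the solution therefore exists on $[t_J,t_n]$ and obeys \eqref{gronwall} for every $k$. Letting $n\to\infty$ and using the Arzel\`a--Ascoli theorem, we obtain a solution $u=\tilde u+w\in C([t_J,\infty);H^\infty)$ that obeys \eqref{gronwall}.

As $t\to\infty$, both $w$ and $U_{lo}$ tend to zero in every $H^k$, because $R_j^{1/2}\eps_j\le L\eps_j^{1/3}$. Thus \eqref{uhi} gives (i) with $E=c_0\delta^2$. By interpolation \eqref{uhi} also gives $\|U_{hi}\|_{H^s}\lesssim\delta N_j^{s-1}$ for $s\ge0$, and the matching lower bound for $s\ge1$. Since $t\sim\delta^{-2}j^6N_j^2$ on the $j$th stage, and $v$ scatters, (ii) and (iii) follow. Finally
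$$\|u(t_J)\|_{H^k}\lesssim\delta N_J^{k-1}+J^{-1/2},$$
which tends to zero as $J\to\infty$ if $\delta=\exp(-J^{3/2})$. If instead $\delta^2=E/c_0$, then $\|u(t_J)\|_{H^1}^2\to E$. A translation in time completes the proof.

\section{The trapped modes}\label{modes-sec}

Let $\T^2:=(\R/2\pi\Z)^2$, and for $\kappa\in\Z^2$ write $|\kappa|^2:=\kappa_1^2+\kappa_2^2/\phi$. Put $\mu_*:=4\sqrt2$ and $\ell:=\pi/(2\sqrt{\mu_*})$. Let $W(r):=0$ for $|r|\le\ell$ and
$$W(r):=\exp\big(-(|r|-\ell)^{-1/1000}\big)\quad\hbox{for }|r|>\ell,$$
and let $\alpha:=(1+W)^{-2}$. On the slab $\{|r|\le\ell+3\}\times\T^2$ we take
$$g:=(1+W)^2dr^2+(1+W)^{-1}(d\theta_1^2+\phi\,d\theta_2^2).$$
The volume element is a constant multiple of $dr\,d\theta$, so
$$H\big(f(r)e^{i\kappa\cdot\theta}\big)=\big(|\kappa|^2f+H^\perp_{|\kappa|^2}f\big)e^{i\kappa\cdot\theta},\qquad H^\perp_\lambda:=-\partial_r\alpha\partial_r+\lambda W.$$
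We close off the end $r=-\ell-3$ with a solid torus carrying a smooth metric of the form $d\rho^2+f_1(\rho)^2d\theta_1^2+f_2(\rho)^2d\theta_2^2$. We require $f_1,f_2$ to be constant on an interval whose length $\ell'$ will be chosen in Lemma \ref{catalyst}. We identify the result with a solid torus of revolution in $\R^3$, so that $\theta_1\mapsto-\theta_1$ and $\theta_2\mapsto-\theta_2$ are reflections in coordinate planes. Then $M$ is any compact perturbation that extends this metric and is invariant under both reflections, with $R_0$ so large that $B(0,R_0)$ contains the solid torus. Functions invariant under both reflections are called \emph{even}.

Let $\mu_1(\lambda)<\mu_2(\lambda)<\dots$ be the Dirichlet eigenvalues of $H^\perp_\lambda$ on $I:=[-\ell-1,\ell+1]$, and let $h_\lambda$ be the positive normalized ground state.

\begin{lemma}[Transverse spectrum]\label{transverse}
As $\lambda\to\infty$ we have $\mu_n(\lambda)=n^2\mu_*(1+O(\log^{-1000}\lambda))$ uniformly for $n\le\lambda^{1/10}$, and $h_\lambda$ converges uniformly to $h:=\ell^{-1/2}\cos(\sqrt{\mu_*}\,r)1_{|r|\le\ell}$. Moreover $y^{1001}\frac{d}{dy}\mu_1(e^y)$ has a positive finite limit as $y\to\infty$.
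\end{lemma}

\begin{proof}
Testing on functions supported in $[-\ell,\ell]$ gives $\mu_n\le n^2\mu_*$. Let $d:=\log^{-1000}\lambda$ and $d_1:=2^{1000}d$. We have $\lambda W\ge\lambda^{1/2}$ for $|r|\ge\ell+d_1$, and $W\le\lambda^{-1/4}$ for $|r|\le\ell+2d_1$. A unit vector in the span of the first $n$ eigenfunctions therefore has mass $O(\lambda^{-3/10})$ in $|r|\ge\ell+d_1$. Cutting it off between $\ell+d_1$ and $\ell+2d_1$ and using the min-max principle, we get
$$\frac{n\pi}{2\ell+4d_1}\le\mu_n^{1/2}\big(1+O(\lambda^{-1/10})\big).$$
This proves the first claim. The second follows because the $h_\lambda$ are bounded in $H^1(I)$, and any limit point is a ground state on $[-\ell,\ell]$.

With $\lambda=e^y$ we have $\frac{d}{dy}\mu_1=\lambda\int Wh_\lambda^2$. The function $(\alpha h_\lambda')^2+\alpha(\mu_1-\lambda W)h_\lambda^2$ has derivative $(\alpha(\mu_1-\lambda W))'h_\lambda^2$, and $h_\lambda'(0)=0$, so
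\begin{equation}\label{flux}
\mu_1h_\lambda(0)^2-(\alpha h_\lambda')^2(\ell+1)=\int_\ell^{\ell+1}\big(\lambda(\alpha W)'-\mu_1\alpha'\big)h_\lambda^2\,dr.
\end{equation}
Fix a small $\gamma>0$. For $r-\ell\le(1-\gamma)d$, both $\lambda W$ and $\lambda W'$ are $O(\lambda^{-c})$ with $c=c(\gamma)>0$. For $r-\ell\ge(1+\gamma/2)d$ we have $\lambda W\ge\lambda^c$, and comparison with exponentials shows that $h_\lambda,h_\lambda'=O(\lambda^{-10})$ for $r-\ell\ge(1+\gamma)d$. In the remaining zone the integrand in \eqref{flux} is $(1+O(\gamma))10^{-3}y^{1001}\lambda Wh_\lambda^2$ for large $\lambda$. The left side of \eqref{flux} tends to $\mu_*/\ell$, and $\gamma$ is arbitrary, so the last claim follows.
\end{proof}

We next choose the wave vectors. For $X\in\Z[\phi]$ let $X^*$ be its Galois conjugate, $\Nm X:=XX^*$ its norm, and $\pi(X):=(X-X^*)/\sqrt5\in\Z$. The \emph{height} of an element of $\Z[\phi]$ or $\Z[\phi]^2$ is the largest modulus of its coefficients in the basis $1,\phi$. For $Z=(X,Y)\in\Z[\phi]^2$ put
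$$SZ:=(Y,\phi X),\qquad q(Z):=X^2+Y^2/\phi,\qquad (X_j,Y_j):=S^jZ,\qquad \kappa_j(Z):=(\pi(X_j),\pi(Y_j)).$$
Then $S^2=\phi$ and $q(SZ)=\phi q(Z)$. The pair $(\Nm X_j,\Nm Y_j)$ is obtained from $(\Nm X,\Nm Y)$ by a signed permutation that depends only on $j$ mod $4$. If $Z$ has height at most $L$ and $m\in\Z^2$ has $|m|\le L$, then $X_j^*,Y_j^*=O(L/N_j)$, and so
\begin{equation}\label{length}
\begin{split}
|\kappa_j(Z)+m|^2={}&\tfrac15N_j^2q(Z)+\tfrac2{\sqrt5}(m_1X_j+m_2Y_j/\phi)\\
&+\big(m_1^2-\tfrac25\Nm X_j\big)+\big(m_2^2-\tfrac25\Nm Y_j\big)/\phi+O(L/N_j).
\end{split}
\end{equation}
Let
$$A_1:=(\phi,1),\qquad A_2:=SA_1=(1,\phi^2),\qquad A_3:=SA_2=(\phi^2,\phi).$$
Then $q(A_l)=2\phi^l$. The first coordinates of $A_1,A_2,A_3$ have norms $-1,1,1$, and the second coordinates have norms $1,1,-1$. Define
$$\kk_j:=\kappa_j(A_1),\qquad \omega_j:=|\kk_j|^2+\mu_1(|\kk_j|^2),\qquad \tau_j:=\omega_j+\omega_{j+1}-\omega_{j+2}.$$
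In terms of Fibonacci numbers, $\kk_{2n}=(\Fib_{n+1},\Fib_n)$ and $\kk_{2n+1}=(\Fib_n,\Fib_{n+2})$. Each coordinate of $\kk_{j+2}$ is the sum or the difference of the corresponding coordinates of $\kk_{j+1}$ and $\kk_j$. Since $q(A_1)+q(A_2)=q(A_3)$, it follows from \eqref{length} and Lemma \ref{transverse} that $\tau_j$ converges along each residue class mod $4$, to a limit within $\frac25(3+1/\phi)$ of $\mu_*$. In particular $4\le\tau_j\le8$ for large $j$.

Fix a Gevrey bump function $\zeta(r)$, equal to $1$ for $|r|\le\ell+1/2$ and supported in the interior of $I$. The trapped modes are
$$e_j:=\zeta e_j^0,\qquad e_j^0:=c\,h_{|\kk_j|^2}(r)\cos(\kk_{j,1}\theta_1)\cos(\kk_{j,2}\theta_2),$$
with $c>0$ chosen so that $e_j^0$ has unit norm in $L^2(I\times\T^2,dg)$.

We use the following standard facts \cite[Chapters 3 and 4]{dz}. For $\tau>0$ the outgoing resolvent $\RR(\tau):=(H-\tau-i0)^{-1}$ maps $L^2_{comp}$ to $H^2_{loc}$, continuously in $\tau$, and $\RR(\tau)f$ and its derivatives are $O(1/|x|)$ at infinity, locally uniformly in $\tau$. We have $\operatorname{Im}\langle\RR(\tau)f,f\rangle\ge0$, and by Rellich's theorem equality forces $\RR(\tau)f$ to have compact support.

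\begin{lemma}[The catalyst]\label{catalyst}
The length $\ell'$ can be chosen so that for all large $j$ there is a real even solution of $H\psi_j=\tau_j\psi_j$ with
$$|\nabla^k\psi_j|\lesssim\langle x\rangle^{-1},\qquad \int\psi_j\,e_j^0e_{j+1}^0e_{j+2}^0\,dg\gtrsim1.$$
\end{lemma}

\begin{proof}
Regard $h^3$ as a function on $M$ and let $\psi_j:=\operatorname{Im}\RR(\tau_j)h^3$. The pointwise bounds follow from the facts above and elliptic regularity. The product of the six cosines has mean $1/16$, and its other Fourier modes tend to infinity with $j$. By Lemma \ref{transverse} it thus suffices to show that $\operatorname{Im}\langle\RR(\tau)h^3,h^3\rangle\ne0$ for each of the finitely many limit points $\tau$ of $\tau_j$.

Let $y$ be the non-zero smooth $\theta$-independent solution of $Hy=\tau y$ on the solid torus. If the imaginary part vanished, then by unique continuation $\RR(\tau)h^3$ would vanish outside the part $r\le\ell$ of the solid torus, and integration by parts would give $\int h^3y\,dg=0$. On the cylinder of length $\ell'$ the function $y$ is a non-zero sinusoid. The integral $\int h^3y\,dg$ is a linear functional of the Cauchy data of $y$ at the outer end of this cylinder. The functional is not zero, because
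$$\int h^3\cos(\sqrt\tau\,r)\,dr\ge\int h^3\cos(2\sqrt{\mu_*}\,r)\,dr>0.$$
Hence $\int h^3y\,dg$ is a non-zero sinusoid as a function of $\ell'$, and we need only avoid a discrete set of lengths.
\end{proof}

\section{Absence of further resonances}\label{res-sec}

In this section and the next two we work on a single stage. We drop the subscript $j$ from $N,\eps,\eta,T,R,\tau,\psi$, and we label the modes $j,j+1,j+2$ by $l=1,2,3$.

A \emph{harmonic} of \emph{type} $(a,b)\in\Z^2$, where $|a|,|b|\le j^8$, consists of $Z\in\Z[\phi]^2$ of height at most $j^8$ and $m\in\Z^2$ with $|m|_\infty\le j^{26}$, subject to
\begin{equation}\label{parity}
Z\equiv aA_1+bA_2\pmod 2.
\end{equation}
Its wave vector and frequency are
$$\kappa:=\kappa_j(Z)+m,\qquad \sigma=\sigma(a,b):=(1-b)\omega_1+(1-a)\omega_2+(a+b-1)\omega_3.$$
Thus the types $(0,0),(1,0),(0,1),(1,1)$ have frequencies $\tau,\omega_1,\omega_2,\omega_3$, and $A_3\equiv A_1+A_2$ mod $2$. A non-zero element of $\Z[\phi]$ of height at most $L$ has modulus at least $1/L$, so $\kappa$ determines $Z$ and $m$. We call a harmonic \emph{low} if $(a,b,Z)=0$. We call it \emph{principal} if its type is $(1,0)$, $(0,1)$ or $(1,1)$, if $m=0$, and if $Z$ equals $A_1$, $A_2$ or $A_3$ respectively up to the signs of its coordinates.

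\begin{proposition}[Small divisors]\label{divisors}
A harmonic that is not low satisfies $N^2/L\le|\sigma|+|\kappa|^2\le LN^2$ and one of the following.
\begin{itemize}
\item[(I)] $\big||\kappa|^2-\sigma\big|\ge N/L$.
\item[(II)] $\big||\kappa|^2-\sigma\big|\le L$, and either the harmonic is principal or $\big||\kappa|^2+\mu_n(|\kappa|^2)-\sigma\big|\ge1/L$ for all $n\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply the combination that defines $\sigma$ to the terms of \eqref{length}. It turns the $q(A_l)$ into $2\phi(a+b\phi)$, which gives the first claim. It turns the norms of the first and second coordinates into $2b-1$ and $3-2a-2b$. Let $(\nu_1,\nu_2)$ be the image of this last pair under the signed permutation from Section \ref{modes-sec}, and let $\bar\mu$ be the same combination of the $\mu_1(|\kk_l|^2)$. Then
$$|\kappa|^2-\sigma=\tfrac15N^2D_2+\tfrac2{\sqrt5}D_1+D_0-\bar\mu+O(L/N),$$
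where $D_2:=q(Z)-2\phi(a+b\phi)$, $D_1:=m_1X_j+m_2Y_j/\phi$, and
$$D_0:=\big(m_1^2-\tfrac25(\Nm X_j-\nu_1)\big)+\big(m_2^2-\tfrac25(\Nm Y_j-\nu_2)\big)/\phi.$$
Both $D_2$ and $\phi^{-\lfloor j/2\rfloor}D_1$ lie in $\Z[\phi]$ and have height at most $L$, so (I) holds unless $D_2=D_1=0$. Assume from now on that they vanish. Then $||\kappa|^2-\sigma|\le L$ and $|\kappa|^2\ge N^2/L$.

The element $5D_0\in\Z[\phi]$ has height $O(j^{52})$, so by Lemma \ref{transverse} only $n=O(j^{26})$ need be considered. For these,
$$|\kappa|^2+\mu_n(|\kappa|^2)-\sigma=D_0+(n^2-1)\mu_*+O(j^{-900}).$$
Five times the main term is an algebraic integer of degree at most four whose conjugates are $O(j^{52})$. It is thus $\gtrsim j^{-156}$ in modulus unless it vanishes. As $\sqrt2\notin{\mathbf Q}(\phi)$, we are left with the case $n=1$, $D_0=0$.

\divider{Step 1: $m=0$.} Both brackets in $D_0$ vanish, so $m_1,m_2$ are even, and $\Nm X_j,\Nm Y_j$ are odd because $\nu_1,\nu_2$ are. Hence $Y_j\ne0$ in the field $\Z[\phi]/2$ of four elements, in which $\phi^3=1$. The relation $X\equiv\phi Y$ mod $2$ holds for $A_1$ and is preserved by $S$, so by \eqref{parity} it holds for $Z$ and for $S^jZ$. If $m\ne0$, let $m'$ be $m$ divided by the greatest common divisor of its entries. Then $D_1=0$ gives $m_1'\phi^2+m_2'\equiv0$ mod $2$, which is impossible. So $m=0$, and
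\begin{equation}\label{dioph}
q(Z)=2\phi(a+b\phi),\qquad \Nm X=2b-1,\qquad \Nm Y=3-2a-2b.
\end{equation}

\divider{Step 2: $a+2b\ge c(|a|+|b|)-C$.} Write $X=x_1\phi+x_0$ and $Y=\phi(y_1\phi+y_0)$. The first equation in \eqref{dioph} reads
$$2b=x_1^2+x_0^2+y_1^2+2y_0y_1,\qquad 2a+2b=x_1^2+2x_0x_1+2y_1^2+2y_0y_1+y_0^2.$$
We insert this into the other two, using $\Nm X=x_0^2+x_0x_1-x_1^2$ and $\Nm Y=y_1^2-y_0y_1-y_0^2$, and find
\begin{equation}\label{pell}
x_0x_1=1-y_1^2,\qquad y_0y_1=1-x_1^2-y_1^2.
\end{equation}
Consequently
\begin{equation}\label{a2b}
2(a+2b)=x_0^2+y_0^2-2x_1^2-3y_1^2+6.
\end{equation}
If $x_1y_1=0$, then $x_1,y_1$ are bounded by \eqref{pell}. Otherwise they are coprime and both divide $x_1^2+y_1^2-1$, so $x_1^2+y_1^2-1=dx_1y_1$ for an integer $d$, and $x_0=x_1-dy_1$, $y_0=-dx_1$. The relation $X\equiv\phi Y$ says that $x_1\equiv y_0$ and $x_0\equiv y_0+y_1$ mod $2$, and this forces $d$ to be odd. If $|d|=1$ then $x_1,y_1$ are again bounded. If $|d|\ge3$ then
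$$x_0^2+y_0^2=x_1^2+2+(d^2-2)(x_1^2+y_1^2)\ge7(x_1^2+y_1^2).$$
In all cases $x_1^2+y_1^2\le\frac17(x_0^2+y_0^2)+C$. Hence $|a|+|b|\lesssim1+x_0^2+y_0^2$, and the claim follows from \eqref{a2b}.

\divider{Step 3: the effect of the walls.} Up to errors $O(L/N)$, the ratios of $|\kk_2|^2$, $|\kk_3|^2$, $|\kappa|^2$ to $|\kk_1|^2$ are $\phi$, $\phi^2$, $a+b\phi$. We have $a+b\phi>0$ and $|\log(a+b\phi)|\lesssim\log(2+|a|+|b|)$. The last claim of Lemma \ref{transverse} therefore gives, for some constant $c>0$,
$$\bar\mu-\mu_1(|\kappa|^2)=cj^{-1001}\big(G(a,b)+o(1)(1+|a|+|b|)\big),$$
where $G(a,b):=(a+2b-1)\log\phi-\log(a+b\phi)$. By Step 2, $|G(a,b)|\gtrsim1+|a|+|b|$ unless $G(a,b)=0$. So (II) holds except possibly when $a+b\phi=\phi^p$ with $p=a+2b-1$.

In that case $(a,b)=(\Fib_{p-1},\Fib_p)$ and $\Fib_{p+2}=p+1$. The only integer solutions are $p=0,1,2$, which give the types $(1,0),(0,1),(1,1)$. By \eqref{dioph}, $X$ and $Y$ are then units. So $X^2$ and $Y^2/\phi$ are an even and an odd power of $\phi$ with sum $2\phi^{p+1}$. The larger lies strictly between $\phi^{p+1}$ and $2\phi^{p+1}$, and hence equals $\phi^{p+2}$. This determines $Z$ up to signs, and the harmonic is principal.
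\end{proof}

\section{The inner expansion}\label{exp-sec}

We look for the inner solution as a polynomial in indeterminates $z_1,z_2,z_3,\beta_0,\beta_1,\dots$ and their conjugates. The $z_l$ will be the amplitudes of the trapped modes, and the $\beta_i$ will be derivatives of the envelope of the catalyst. We give $z_1,z_2,z_3$ the \emph{weight} $1$ and the \emph{types} $(1,0),(0,1),(1,1)$, and we give $\beta_i$ the weight $2i+1$ and the type $(0,0)$. Conjugation preserves weight and reverses type, and both are additive. Only monomials $\mm$ with one more unconjugated than conjugated factor will occur. We seek
$$\Phi=\sum_\mm\mm\,\Phi_\mm(x),\qquad P_l=\sum_\mm\mm\,P_{l,\mm}\quad(l=1,2,3),$$
with weights at most $n_*:=j^8$, where $P_l$ has constant coefficients and contains only monomials of weight at least $3$ and of the type of $z_l$. We will substitute functions of time satisfying
\begin{equation}\label{ode}
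i\dot z_l=\omega_lz_l+P_l,\qquad \beta_i=e^{-i\tau t}\partial_t^i\beta(t).
\end{equation}
Then $i\partial_t\mm=\sigma(a,b)\mm+\DD\mm$ for $\mm$ of type $(a,b)$, where $\DD$ is the derivation with
$$\DD z_l=P_l,\qquad \DD\bar z_l=-\overline{P_l},\qquad \DD\beta_p=i\beta_{p+1},\qquad \DD\bar\beta_p=i\bar\beta_{p+1}.$$
It preserves type and raises weight by at least $2$.

We first set up norms for the coefficients. Let $L_0$ be a power of $j$ which exceeds $j^{27}$ and the quantities $L$ in Proposition \ref{divisors}, and is so large that for $i\le3j^{17}$ the $i$th derivatives of $W,\alpha^{\pm1},\zeta$ are $O(L_0^i)$ and
\begin{equation}\label{wderiv}
N^2|W^{(i)}|\le L_0^i(1+N^2W).
\end{equation}
To see that this is possible, note that Cauchy's estimates give $|W^{(i)}|\le(Cid^{-1.001})^iW$ for $d=|r|-\ell>0$. This proves \eqref{wderiv} when $d\ge j^{-20000}$, and shows that $N^2|W^{(i)}|\le1$ for smaller $d$. Put
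$$\Lambda:=L_0^{20},\quad w:=1+N^2W/\Lambda,\quad K:=j^{18},\quad p_n:=(2n_*-n)j^9,\quad I_n:=\{|r|\le\ell+3-n/n_*\}.$$

A \emph{coefficient} of weight $n\le n_*$ and type $(a,b)$ is a sum $f=f^{hi}+f^{lo}$ of two smooth even functions of the following form.
\begin{itemize}
\item $f^{hi}=\sum_\kappa f_\kappa(r)e^{i\kappa\cdot\theta}$, summed over the harmonics of type $(a,b)$ with $Z$ of height at most $n$ and $|m|_\infty\le nK$, where each $f_\kappa$ is supported in the support of $\zeta$.
\item $f^{lo}$ is defined on $B(0,3R)$, vanishes unless $(a,b)=0$, and has the form $\sum_{|m|_\infty\le nK}f^{lo}_m(r)e^{im\cdot\theta}$ on $I_n\times\T^2$.
\end{itemize}
For a given $k\ge1$ its norm is
\begin{align*}
\|f\|_n:={}&\sum_\kappa\max_{i\le p_n}(n\Lambda)^{-i}\sup_Iw^{p_n-i}|\partial_r^if_\kappa|+\sum_m\max_{i\le p_n}(n\Lambda)^{-i}\sup_{I_n}|\partial_r^if^{lo}_m|\\
&+\|f^{lo}\|_{C^k(B(0,3R))}+R^{-1/2}\|f^{lo}\|_{H^k(B(0,3R))}.
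\end{align*}
In particular $\|f^{hi}\|_{C^k}\le LN^k\|f\|_n$. We write $\|f\|_n'$ for the stronger norm obtained on replacing $p_n,I_n$ by $p_{n-1},I_{n-1}$ in both the definition and the norm. The low part of a product is by definition the product of the low parts. The Leibniz rule and the binomial theorem give
\begin{equation}\label{algebra}
\|f_1f_2\bar f_3\|'_{n_1+n_2+n_3}\lesssim\|f_1\|_{n_1}\|f_2\|_{n_2}\|f_3\|_{n_3},\qquad \|f\|'_{n'}\le\|f\|_n\quad(n'>n).
\end{equation}

\begin{lemma}[Inversion]\label{inversion}
Let $Q$ be a coefficient of weight $n$ and type $(a,b)$ with $\|Q\|_n'\le1$, and let $\sigma=\sigma(a,b)$. If $(a,b)$ is the type of some $z_l$, put $P:=-\langle Q,e_l^0\rangle$; otherwise omit the term $Pe_l$ below. Then there is a coefficient $f$ of the same weight and type, linear in $Q$, with
$$\|f\|_n\le LR,\qquad \|(H-\sigma)f-Pe_l-Q\|_{C^k(B(0,2R))}\lesssim e^{-cj^9}.$$
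If $(a,b)\ne0$, then $f$ is obtained from $Q$ and $\sigma$ by a rule that does not involve $j$.

Moreover $\|e_l\|_1\le L$ and $\|(H-\omega_l)e_l\|_{C^k}\lesssim e^{-cj^9}$, where $e_l$ is regarded as a high part. After a real modification on the slab, of size $O(e^{-cj^9})$ in every $C^k$, we also have $\|\psi\|_1\le L$, where $\psi$ is regarded as a low part.
\end{lemma}

\begin{proof}
We move the low harmonics of $Q^{hi}$ into $Q^{lo}$, which costs a factor $L$, and treat the other harmonics one at a time. Write $D:=|\kappa|^2-\sigma$ and $H^\perp:=H^\perp_{|\kappa|^2}$. Alternative (I) of Proposition \ref{divisors} holds exactly when $|D|>(|\sigma|+|\kappa|^2)^{1/4}$, a condition free of $j$. We use repeatedly that $(n\Lambda+CL_0)^i\le2(n\Lambda)^i$ for $i\le p_0$.

\divider{Case (I).} Put $\nu:=\lceil\log^8(|\sigma|+|\kappa|^2)\rceil\sim j^8$ and
$$f_\kappa:=\sum_{0\le i<\nu}D^{-i-1}(-H^\perp)^iQ_\kappa.$$
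By \eqref{wderiv}, an application of $H^\perp$ multiplies the weighted norm by at most $L$ if the exponent $p$ is lowered by $2$. Since $p_{n-1}-p_n\ge2\nu$ and $|D|\ge N/L$, the sum is bounded as required. The error $(-H^\perp/D)^\nu Q_\kappa$ carries a factor $(L/N)^\nu\le e^{-cj^9}$.

\divider{Case (II).} Let $p:=p_{n-1}$. Suppose that $(H^\perp+D)u=F$ on $I$ with Dirichlet conditions, that $\|u\|_{L^2}\le A$, and that $|F^{(i)}|\le A(n\Lambda)^iw^{i-p}$ for $i\le p$. We claim that
\begin{equation}\label{agmon}
|u^{(i)}|\le LA(n\Lambda)^iw^{i-p}\qquad(i\le p).
\end{equation}
The energy identity gives $\|u\|_{H^1}\le LA$. This proves the case $i=0$ on the set $N^2W\le\Lambda^{1/2}$, where $w^p\le2$. Off this set $|\kappa|^2W+D\ge L_0^8$, while \eqref{wderiv} gives $|\partial_r\alpha\partial_rw^{-p}|\lesssim L_0^4w^{-p}$. So $(H^\perp+D)w^{-p}\ge w^{-p}$ there, and the maximum principle finishes the case $i=0$. The equation now gives $|(\alpha u')'|\le LAw^{1-p}$. The case $i=1$ follows by interpolation on intervals of length $L_0^{-2}$, on which $w^p$ varies by a bounded factor. Finally, differentiate
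\begin{equation}\label{second}
u''=\alpha^{-1}\big((|\kappa|^2W+D)u-\alpha'u'-F\big)
\end{equation}
$i$ times. If \eqref{agmon} holds up to order $i+1$ with a constant $A'\ge A$ in place of $LA$, we obtain $|u^{(i+2)}|\lesssim L_0A'(n\Lambda)^{i+1}w^{i+2-p}$. Since $\Lambda\gg L_0$, the same constant $A'$ serves at order $i+2$. This proves \eqref{agmon}.

Taking $u=h_{|\kk_l|^2}$ and $F=0$ gives the claims about $e_l$, since $w\ge N$ wherever $\zeta\ne1$. For a non-principal harmonic we take $F:=Q_\kappa$, and Proposition \ref{divisors} bounds $\|u\|_{L^2}$. For a principal harmonic we take $F$ to be the part of $Q_\kappa$ orthogonal to the ground state, choose $u$ orthogonal to it as well, and use $\mu_2-\mu_1\ge1$. As $Q$ is even, the four parts that were removed add up to $-Pe_l^0$. In both cases we set $f_\kappa:=\zeta u$. The errors are supported where $\zeta\ne1$, so they are acceptable by \eqref{agmon}.

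\divider{The low part.} Here $\sigma=\tau$. Let $F:=\chi(x/2R)Q^{lo}$ and $u:=\RR(\tau)F$. The free outgoing resolvent $\RR_0$ has kernel $O(|x-y|^{-1})$, and $\|\RR_0F\|_{L^2(B(0,4R))}\lesssim R\|F\|_{L^2}$ by the Agmon--H\"ormander estimate \cite{ah}. Hence
$$\|\RR_0F\|_{L^\infty(B(0,4R))}+R^{-1/2}\|\RR_0F\|_{L^2(B(0,4R))}\lesssim R^{1/2}\|F\|_{L^2}\le LR.$$
The same bound holds for $u=\RR_0F-\RR(\tau)(H-H_0)\RR_0F$, because $(H-H_0)\RR_0F$ is supported in $B(0,R_0)$ and has $L^2$ norm at most $LR$. Elliptic estimates on unit balls then give the $C^k$ and $H^k$ bounds on $B(0,3R)$.

For $|m|_\infty>nK$ the Fourier mode $u_m$ solves $(H^\perp_{|m|^2}+|m|^2-\tau)u_m=0$ on $I_{n-1}$. By comparison with exponentials it is $O(LRe^{-c|m|/n_*})$ on $I_{n-1/2}$, and a derivative costs a factor $O(|m|)$. We obtain $f^{lo}$ from $u$ by subtracting these modes, multiplied by a cutoff that equals $1$ on $I_n$ and is supported in $I_{n-1/2}$. As $K/n_*=j^{10}$, the change is acceptable. The derivatives of the $O((nK)^2)$ remaining modes are bounded by the induction based on \eqref{second}, with no weight. The same argument with zero source applies to $\psi$.
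\end{proof}

From now on $\psi$ is the modified function. The part of $\Phi$ of weight one is
$$\Phi_1:=z_1e_1+z_2e_2+z_3e_3+\beta_0\psi.$$
For $\mm$ of weight $3\le n\le n_*$, let $Q_\mm$ be the coefficient of $\mm$ in $\DD(\Phi-\sum_lz_le_l)-\NN(\Phi)$. It involves only terms of $\Phi$ and $P_l$ of lower weight. We define $\Phi_\mm$ and $P_{l,\mm}$ by applying Lemma \ref{inversion} to $Q_\mm$.

Let $a_n,b_n,s_n$ be the sums of $\|\Phi_\mm\|_n$, $|P_{l,\mm}|$, $\|Q_\mm\|'_n$ over the monomials of weight $n$. Then $a_1\le L$, $a_n\le LRs_n$ and $b_n\le Ls_n$. By \eqref{algebra},
$$s_n\lesssim na_{n-2}+n\sum_{\substack{n_1+n_2=n+1\\ n_1,n_2\ge3}}b_{n_1}a_{n_2}+\sum_{n_1+n_2+n_3=n}a_{n_1}a_{n_2}a_{n_3}.$$
If $L_1$ is a sufficiently large power of $j$, it follows by induction that
\begin{equation}\label{growth}
a_n\le L_1^{n-2}R^{(n-1)/2},\qquad b_n\le L_1^{n-2}R^{(n-3)/2}\qquad(3\le n\le n_*).
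\end{equation}
Indeed, these bounds at lower weights give $s_n\le LL_1^{n-3}R^{(n-3)/2}$ with $L$ independent of $L_1$.

Now substitute values that satisfy
\begin{equation}\label{sizes}
|z_l|\lesssim\eps,\qquad|\beta_0|\lesssim\eta\eps,\qquad|\beta_i|\le(L\eps)^{2i+1}\quad(i\le n_*).
\end{equation}
A monomial of weight $n$ is then at most $(L\eps)^n$. Since $\eps R^{1/2}\le L\eps^{1/3}$, the terms of weight $n$ in $\Phi$ have total norm at most $L\eps(L\eps^{1/3})^{n-1}$. Writing $\Phi':=\Phi-\Phi_1$, and $P_l^{(3)}$ for the part of $P_l$ of weight $3$, we obtain
\begin{gather}
N^{-k}\|\Phi'^{\,hi}\|_{C^k}+\|\Phi'^{\,lo}\|_{C^k(B(0,3R))}+R^{-1/2}\|\Phi'^{\,lo}\|_{H^k(B(0,3R))}\le L\eps^{5/3},\label{corr}\\
|P_l-P_l^{(3)}|\le L\eps^{11/3}.\label{pcorr}
\end{gather}
If \eqref{ode} also holds, then
\begin{equation}\label{residual}
\|i\Phi_t-H\Phi-\NN(\Phi)\|_{C^k(B(0,2R))}\lesssim e^{-cj^9}.
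\end{equation}
Indeed, the terms of weight at most $n_*$ are the errors of Lemma \ref{inversion}. By \eqref{growth} the remaining terms add up to at most $(NR)^C(L\eps^{1/3})^{n_*}$.

Finally we compare consecutive stages. A monomial in $z_2,z_3$ and their conjugates has a type with $b=1$, so it has no low part and does not occur in $P_1$. The recursion is therefore closed on these monomials. In the same way, in stage $j+1$ it is closed on the monomials in $z_1,z_2$ and their conjugates, whose types have $a+b=1$. These two restricted recursions start from the same two modes and follow the same rule, so they agree up to weight $j^8$. The terms of higher weight in stage $j+1$ are controlled by \eqref{growth}. Hence, for $z,z'=O(\eps)$ and with all $\beta_i$ equal to zero,
\begin{equation}\label{match}
\big\|\Phi^{\text{stage }j}(0,z,z')-\Phi^{\text{stage }j+1}(z,z',0)\big\|_{C^k}\lesssim e^{-cj^9}.
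\end{equation}

\section{The amplitude equations}\label{amp-sec}

We now choose the envelope $\beta$.

\begin{lemma}[One stage]\label{stage}
Let $z_2^+,z_3^+\in\C$ have moduli in $[\eps/2,2\eps]$. There are $\beta\in C^\infty_c((t_j,t_{j+1}))$ and a solution of \eqref{ode} on $[t_j,t_{j+1}]$ that obey \eqref{sizes} and
$$z(t_{j+1})=(0,z_2^+,z_3^+),\qquad z_3(t_j)=0.$$
Along this solution, $|z_1|^2+|z_3|^2$ and $|z_2|^2+|z_3|^2$ are constant up to $O(L\eps^{5/2})$.
\end{lemma}

\begin{proof}
The types of $\beta_0,z_1,z_2,z_3$ are the vertices of the unit square. Listing the monomials of weight $3$ of each type, we find
$$P_1^{(3)}=V_1z_1+\Gamma\beta_0z_3\bar z_2,\qquad P_2^{(3)}=V_2z_2+\Gamma\beta_0z_3\bar z_1,\qquad P_3^{(3)}=V_3z_3+\Gamma\bar\beta_0z_1z_2.$$
Here $V_l=c_{l0}|\beta_0|^2+\sum_ic_{li}|z_i|^2$ with real bounded $c_{li}$, and $\Gamma=2\int\psi\zeta^2e_1^0e_2^0e_3^0\,dg\sim1$ by Lemma \ref{catalyst}. Let $s:=(t-t_j)/T\in[0,1]$, and write
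$$z_l=\eps e^{-i\omega_lt-i\Theta_l(s)}y_l(s),\qquad \beta=-i\eta\eps\Gamma^{-1}e^{-i(\Theta_1+\Theta_2-\Theta_3)}\gamma(s),$$
with real phases $\Theta_l$. As long as \eqref{sizes} holds, \eqref{ode} and \eqref{pcorr} give
\begin{equation}\label{yode}
\begin{split}
y_1'&=-\gamma y_3\bar y_2-i(TV_1-\Theta_1')y_1+O(L\eps^{2/3}),\\
y_2'&=-\gamma y_3\bar y_1-i(TV_2-\Theta_2')y_2+O(L\eps^{2/3}),\\
y_3'&=\bar\gamma y_1y_2-i(TV_3-\Theta_3')y_3+O(L\eps^{2/3}),
\end{split}
\end{equation}
where $TV_l=\eta c_{l0}\Gamma^{-2}|\gamma|^2+\eta^{-1}\sum_ic_{li}|y_i|^2$.

Fix a real Gevrey function $\vartheta(s)$, equal to $0$ for $s\le1/2$ and to $\pi/2$ for $s\ge3/4$. With $\rho_l:=|z_l^+|/\eps$ put
$$y_1^0:=\rho_3\cos\vartheta,\qquad y_2^0:=(\rho_2^2+\rho_3^2\cos^2\vartheta)^{1/2},\qquad y_3^0:=\rho_3\sin\vartheta,\qquad\gamma^0:=\vartheta'/y_2^0.$$
Let $\Theta_l'$ be the value of $TV_l$ at $(y^0,\gamma^0)$, and choose $\Theta_l(1)\in[0,2\pi]$ so that the terminal condition becomes $y(1)=y^0(1)$. Then $(y^0,\gamma^0)$ solves \eqref{yode} without the error terms. We take $\gamma:=\gamma^0+\lambda\gamma^1$, where $\gamma^1$ is a fixed real Gevrey bump function on $(1/4,1/2)$ of integral one, and $\lambda\in\C$ has $|\lambda|\le\eps^{1/2}$. The functions $\gamma$ and $\eta\Theta_l$ are uniformly Gevrey, so $\beta$ obeys \eqref{sizes}.

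Linearize \eqref{yode} at the real solution $(y^0,\gamma^0)$. The real part of the perturbation solves a closed system with bounded coefficients. The imaginary part solves a system with bounded coefficients, forced by $O(\eta^{-1})$ times the real part. The linearized propagator is therefore $O(\eta^{-1})$. By a continuity argument, the solution with $y(1)=y^0(1)$ exists on $[0,1]$ and satisfies $y-y^0=O(L\eps^{1/2})$, and $y-y^0$ differs from the linear response to $\lambda$ by $O(L\eps^{2/3})$. That response vanishes for $s\ge1/2$. For $s\le1/2$ we have $y_3^0=\gamma^0=0$, so only its third component is non-zero, and
$$y_3(0)=-\bar\lambda\,y_1^0(0)y_2^0(0)+O(L\eps^{2/3}).$$
The error is continuous in $\lambda$, so Brouwer's theorem gives a $\lambda$ with $y_3(0)=0$. The last claim holds because $(y_1^0)^2+(y_3^0)^2$ and $(y_2^0)^2+(y_3^0)^2$ are constant.
\end{proof}

We can now prove Proposition \ref{inner}. Let $x_j\in\R^2$ be $\eps_j^{-2}$ times the squared moduli of the amplitudes of $e_j$ and $e_{j+1}$ at time $t_j$. Given $n>J$, start with $x_n=(1,\phi)$ and apply Lemma \ref{stage} for $j=n-1,\dots,J$. At each step
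$$x_j=\phi^{-1}\begin{pmatrix}0&1\\1&1\end{pmatrix}x_{j+1}+O(L\eps_j^{1/2}).$$
This linear map has norm one and fixes $(1,\phi)$. Hence $x_j=(1,\phi)+O(\eps_j^{1/3})$, and the hypothesis of the lemma continues to hold. On each stage the solution depends continuously on the parameters $\rho_l$, $\Theta_l(1)$, $\lambda$, which range over a compact set. A diagonal argument as $n\to\infty$ thus produces solutions on all stages which match at the times $t_j$.

On the $j$th stage put $U_{hi}:=\Phi^{hi}$ and $U_{lo}:=\chi_R\Phi^{lo}$, where $\chi_R:=\chi(x/R)$. We have $\|e_l\|_{C^k}\lesssim N^k$, and the $e_l$ have disjoint sets of Fourier modes. Also
$$\sum_l\omega_l|z_l|^2=\omega_1(|z_1|^2+|z_3|^2)+\omega_2(|z_2|^2+|z_3|^2)+O(\eps^2)=(c_0+o(1))\delta^2,$$
with $c_0:=\frac25\phi(1+\phi^2)$. Together with \eqref{corr} this gives \eqref{uhi}. The function $\psi$ is bounded in $W^{k,6}$, and by \eqref{corr} the $W^{k,6}$ norm of $\chi_R\Phi'^{\,lo}$ is at most $LR^{1/6}\eps^{5/3}\lesssim\eta\eps$. Likewise
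$$\|\Phi^{lo}\|_{C^k(B(0,2R))}+R^{-1/2}\|\Phi^{lo}\|_{H^k(B(0,2R))}\lesssim\eta\eps,$$
and \eqref{ulo} follows. The cutoff produces the terms
$$F_1:=2\Phi^{lo}\nabla\chi_R,\qquad F_0:=-\Phi^{lo}\Delta\chi_R+(\chi_R-\chi_R^3)\NN(\Phi^{lo}).$$
They satisfy $R^{1/2}\|F_1\|_{L^2_tH^k_x}\lesssim T^{1/2}\eta\eps=j^{-3}$ and
$$\|F_0\|_{L^1_tH^k_x}\lesssim T(R^{-3/2}\eps+R^{1/2}\eps^3)\le L\eps^{1/3},$$
which is \eqref{fbound}. The remaining error and the jumps are negligible by \eqref{residual} and \eqref{match}. This proves Proposition \ref{inner}.

\section{The exterior region}\label{ext-sec}

We turn to Proposition \ref{outer}. Everything in this section and the next is Euclidean. We need a decomposition into waves that are outgoing or incoming relative to the moving sphere $|x|=at^{2/3}$. Its proof is given in the next section.

\begin{proposition}[Phase space decomposition]\label{psd}
Let $1\le a\le2$ and let $J$ be large. There are operators $P_{out}(s)$ and $P_{in}(s)=1-P_{out}(s)$, strongly continuous in $s\ge t_J$, such that each of them, denoted $P$, has norm at most one on $L^2$ and obeys
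\begin{align}
\|\partial_i^kPf\|_{L^2}&\le\|\partial_i^kf\|_{L^2}+C_k\|f\|_{H^{k-1}},\label{psd1}\\
\|\langle x/R\rangle Pf\|_{H^k}&\lesssim\|\langle x/R\rangle f\|_{H^k}\qquad(R\ge s^{1/2}).\label{psd2}
\end{align}
Suppose further that $f$ is supported in $|x|\ge as^{2/3}$. Let $t\ge t_J$, $t_*:=\max(s,t)$ and $a'\le a-\log^{-20}t_*$. Take $P=P_{out}(s)$ if $t\ge s$ and $P=P_{in}(s)$ if $t<s$. Then
\begin{equation}\label{psd3}
\|e^{-i(t-s)H_0}Pf\|_{L^2(|x|\le a't^{2/3}+2)}\lesssim\exp(-t_*^c)\|f\|_{H^2}.
\end{equation}
\end{proposition}

Define
$$G_af(t):=-i\int_{t_J}^te^{-i(t-s)H_0}P_{out}(s)f(s)\,ds+i\int_t^\infty e^{-i(t-s)H_0}P_{in}(s)f(s)\,ds,$$
so that $(i\partial_t-H_0)G_af=f$. The endpoint Strichartz estimate $\|e^{-itH_0}f\|_{L^2_tL^6_x}\lesssim\|f\|_{L^2}$ of \cite{kt}, Minkowski's inequality and \eqref{psd1} give
\begin{equation}\label{gbound}
\|\partial_i^kG_af\|_{S^0}\le C\|\partial_i^kf\|_{L^1_tL^2_x}+C_k\|f\|_{L^1_tH^{k-1}_x},
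\end{equation}
where $C$ does not depend on $k$, and the last term is absent for $k=0$.

\divider{The first iterate.} Put $f_1:=-F_0-\Div F_1$ and $w_1:=-G_2F_0-\Div G_2F_1$. We claim that $\|w_1\|_{S^k}\lesssim J^{-1/2}$. For $F_0$ this follows from \eqref{gbound} and \eqref{fbound}. For $F_1$ we use the free local smoothing estimate $\|\langle x\rangle^{-1}\nabla e^{-itH_0}f\|_{L^2_{t,x}}\lesssim\|f\|_{\dot H^{1/2}}$, for which see \cite{rt}. After rescaling, dualizing and commuting with derivatives, it gives
\begin{equation}\label{smoothing}
\Big\|\int e^{isH_0}\Div F(s)\,ds\Big\|_{H^k}\lesssim R^{1/2}\|\langle x/R\rangle F\|_{L^2_tH^{k+1}_x}.
\end{equation}
Let $F_{1,j}$ be the restriction of $F_1$ to the $j$th stage. By \eqref{smoothing}, \eqref{psd2} and \eqref{fbound}, $\Div G_2F_{1,j}$ is $O(j^{-3})$ in $L^\infty_tH^k_x$. Before and after the stage it is a free wave, so there it is also $O(j^{-3})$ in $L^2_tW^{k,6}_x$.

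On the stage itself we use the Christ--Kiselev lemma \cite{ck}: if an integral operator in time is bounded from $L^2_t$ to $L^p_t$ with $p>2$, then restricting its kernel to $s<t$ or to $s>t$ multiplies its norm by $O((\frac12-\frac1p)^{-1})$. We take $\frac12-\frac1p=1/\log T_j$ and combine \eqref{smoothing} with the Strichartz estimate into $L^p_tW^{k+1,q}_x$, $\frac2p+\frac3q=\frac32$. On the stage this space embeds in $L^2_tW^{k,6}_x$ with a bounded constant. Hence
$$\|\Div G_2F_{1,j}\|_{S^k}\lesssim j^{-3}\log T_j\lesssim j^{-3/2},$$
and the claim follows on summing in $j$.

\divider{The iteration.} Let $a_n:=1+1/n$ and $\chi_n(t,x):=\tilde\chi(|x|-a_{n+1}t^{2/3})$, where $\tilde\chi:\R\to[0,1]$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Starting from $V_0:=U_{lo}$, define
$$v_n:=\chi_nw_n,\qquad V_n:=V_{n-1}+v_n,\qquad f_{n+1}:=\NN(V_n)-\NN(V_{n-1}),\qquad w_{n+1}:=G_{a_{n+1}}f_{n+1}.$$
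Each $f_n$ is supported in $|x|\ge a_nt^{2/3}$. We claim that
\begin{equation}\label{iterates}
\|v_n\|_{S^k}+\|w_n\|_{S^k}+\|f_{n+1}\|_{L^1_tH^k_x}\lesssim2^{-n}J^{-1/2}.
\end{equation}
By \eqref{ulo} we have $\|U_{lo}\|_{S^k}\lesssim J^{-1/2}$. In estimating a cubic term in $L^1_tL^2_x$, we place the factor with the most derivatives in $L^\infty_tL^2_x$ and the other two in $L^2_tL^\infty_x$, using $W^{1,6}\subset L^\infty$. This gives
$$\|w_{n+1}\|_{S^2}\lesssim\|f_{n+1}\|_{L^1_tH^2_x}\lesssim(\|V_n\|_{S^2}+\|V_{n-1}\|_{S^2})^2\|w_n\|_{S^2},$$
and so \eqref{iterates} holds for $k=2$ once $J$ is large.

For $k\ge3$ we argue by induction on $k$, without increasing $J$. Let $X_n:=\max_i\|\partial_i^kw_n\|_{S^0}$. The terms of $\partial_i^kf_{n+1}$ in which no factor carries all $k$ derivatives are controlled by $S^{k-1}$ norms. The terms containing $\partial_i^kw_n$ have a small coefficient that does not depend on $k$. Thus \eqref{gbound} gives
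$$X_{n+1}\le\tfrac14X_n+C_k2^{-n}J^{-1/2}(1+X_1+\dots+X_n).$$
The discrete Gronwall inequality shows that $\sum X_n\lesssim1$, and then that $X_n\lesssim2^{-n}J^{-1/2}$. Since pure derivatives control mixed ones in $L^2$ and $L^6$, this proves \eqref{iterates}.

\divider{The error.} Put $v:=\sum_nv_n$. It has the required support and bounds, and it solves the required equation with $\EE'=\sum_n\EE_n$, where
$$\EE_n:=[i\partial_t-H_0,\chi_n]w_n+(\chi_n-1)f_n.$$
Consider the $j$th stage. By \eqref{iterates}, the terms with $n>j^9$ contribute $O(T_j2^{-j^9})$, which is negligible. For $n\le j^9$ we have $a_n-a_{n+1}\ge\log^{-20}t_j$. Then $(\chi_n-1)f_n=0$, and the commutator is supported in $|x|\le a_{n+1}t^{2/3}+1$. By \eqref{psd3}, $w_n(t)$ is $O(\exp(-t_j^c))$ in $H^{-1}$ on the ball of radius $a_{n+1}t^{2/3}+2$; the negative index allows for the divergence in $w_1$. Interpolating with \eqref{iterates}, we see that these terms are negligible as well.

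Finally, $e^{itH_0}v(t)$ converges in $H^k$ by Duhamel's formula. The contribution of $\Div F_1$ converges by \eqref{smoothing} and \eqref{fbound}, and all the other source terms lie in $L^1_tH^k_x$. This proves Proposition \ref{outer}.

\section{Proof of the phase space decomposition}\label{psd-sec}

Fix $\Psi$ with $\|\Psi\|_{L^2}=1$ whose Fourier transform is a Gevrey bump function. Differentiating $e^{-it|\xi|^2}\hat\Psi(\xi)$ $n$ times gives $\||x|^ne^{-itH_0}\Psi\|_{L^2}\le(C(|t|+n^C))^n$. Taking $n$ to be a small power of $D$, we obtain
\begin{equation}\label{packet}
\|e^{-itH_0}\Psi\|_{L^2(|x|\ge D)}\lesssim\exp(-D^c)\qquad\hbox{for }D\ge C_0(1+|t|).
\end{equation}
For given $s$ define
$$\Psi_{y,\xi}(x):=e^{i\xi\cdot x}s^{-3/4}\Psi\big((x-y)/s^{1/2}\big),\qquad \mathcal Vf(y,\xi):=(2\pi)^{-3/2}\langle f,\Psi_{y,\xi}\rangle.$$
By Plancherel's theorem $\mathcal V$ is an isometry from $L^2(\R^3)$ into $L^2(\R^6)$. We set
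$$P_{out}(s):=\mathcal V^*1_\Sigma\mathcal V,\qquad\Sigma:=\Big\{(y,\xi):2\xi\cdot\frac y{|y|}\ge\frac23as^{-1/3}\Big\}.$$
Thus a packet is outgoing if its radial velocity is at least that of the sphere $|x|=as^{2/3}$. The $L^2$ bounds and the strong continuity are clear. We have
$$x\Psi_{y,\xi}=y\Psi_{y,\xi}+s^{1/2}(x\Psi)_{y,\xi},\qquad\nabla\Psi_{y,\xi}=i\xi\Psi_{y,\xi}+s^{-1/2}(\nabla\Psi)_{y,\xi}.$$
Hence the commutators of $P_{out}$ with $x$ and with $\nabla$ are, respectively, $s^{1/2}$ and $s^{-1/2}$ times sums of operators of the same form with other Schwartz windows. All such operators are bounded on $L^2$, and iterating gives \eqref{psd1} and \eqref{psd2}.

We now prove \eqref{psd3}, and may assume that $\gamma:=a-a'=\log^{-20}t_*$. By Galilean invariance, $e^{-i(t-s)H_0}\Psi_{y,\xi}$ is centred at $y+2(t-s)\xi$. For the packets that occur in $P$, in either time direction,
$$|y+2(t-s)\xi|\ge|y|+\tfrac23as^{-1/3}(t-s)=|y|-as^{2/3}+a\rho,\qquad\rho:=\frac{s+2t}{3s^{1/3}}.$$
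By concavity $\rho\ge t^{2/3}$. The distance from the centre to the ball in \eqref{psd3} is at least
$$d:=|y|-as^{2/3}+a\rho-a't^{2/3}-2.$$
If $t\ge1000s$, then $d\ge|y|+\frac12ts^{-1/3}$ for every $y$. If $t<1000s$ and $|y|\ge(a-\gamma/6)s^{2/3}$, then $\rho\ge s^{2/3}/3$ gives
$$d\ge(|y|-2s^{2/3})_++\gamma s^{2/3}/6-2.$$
In both cases, since $s$ is large,
$$d/s^{1/2}\ge C_0(1+|t-s|/s)\qquad\hbox{and}\qquad d/s^{1/2}\gtrsim(t_*+|y|)^{1/10}.$$
By \eqref{packet} and scaling, each of these packets has $L^2$ norm $O(\exp(-(t_*+|y|)^c))$ on the ball. Their total contribution is acceptable by the Cauchy--Schwarz inequality, because $\|\langle\xi\rangle^2\mathcal Vf\|_{L^2}\lesssim\|f\|_{H^2}$ and $\langle\xi\rangle^{-2}\in L^2(\R^3)$.

There remain the packets with $t<1000s$ and $|y|<(a-\gamma/6)s^{2/3}$. Such $y$ lie at distance at least $\gamma s^{2/3}/6$ from the support of $f$. By Plancherel's theorem in $\xi$ and \eqref{packet} with $t=0$, the $L^2$ norm of $\mathcal Vf$ over this set is $O(\exp(-s^c)\|f\|_{L^2})$. As $t_*\sim s$ here, this proves \eqref{psd3}. The proofs of Proposition \ref{psd} and of Theorem \ref{main} are complete. \qed

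\end{document}
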